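\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}\enspace}
\title{\bfseries Cutoff and God's number for the\\ $n\times n\times n$ Rubik's cube}
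\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A scramble of the $n\times n\times n$ Rubik's cube starts from the solved position and repeatedly turns a uniformly chosen slice through a uniformly chosen nonzero angle. We prove that this chain has total variation cutoff at $\kappa n^2/(4\log n)$ moves, where $\kappa=\log(24!/4!^6)$. This is the earliest time that counting allows. We also prove that God's number, the distance to the worst position, is asymptotic to the same quantity. Its order was known from work of Demaine, Demaine, Eisenstat, Lubiw and Winslow. The proof of cutoff has two estimates. One bounds the growth of the entropy deficit when the cube is enlarged. The other bounds its decay in time, through a correlation inequality for three-cycles that share one slice turn. The same unknown probability appears in both, and it cancels when size and time increase together.

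\medskip\noindent\emph{2020 Mathematics Subject Classification}: Primary 60J10; Secondary 60B15, 05C12, 94A17.

\noindent\emph{Keywords}: Rubik's cube, cutoff, entropy, mixing time, diameter.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The $n\times n\times n$ Rubik's cube has $6n^2$ colored facelets and $3n$ slices. A \emph{move} turns one slice through $90^\circ$, $180^\circ$ or $270^\circ$. To \emph{scramble} the cube, start from the solved position and make independent uniform moves. We ask how many moves are needed to make the position nearly uniform. We also ask for \emph{God's number}, the least number of moves within which every position can be solved.

There are $9n$ moves and $\exp(\Theta(n^2))$ positions, so both quantities are at least of order $n^2/\log n$. Demaine, Demaine, Eisenstat, Lubiw and Winslow proved that God's number has this order, without determining the constant \cite{ddelw}. To our knowledge even the order of the mixing time was open. We show that the counting bound is asymptotically the answer to both questions.

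A scramble of this length contains barely enough randomness. The proof must therefore show that almost every move adds its full entropy $\log n$ to the position until the cube is mixed. Most of this entropy lies in the order of nearby moves. Carrying one move past many others changes the position by many disjoint three-cycles, and we show that this change can be detected in the outcome.

\subsection{Model and main results}

The cube is held fixed in space. Let $x_0$ be the solved coloring, $\cX_n$ the set of colorings reachable from it, and $\pi$ the uniform law on $\cX_n$. The kernel $P$ applies each move with probability $1/(9n)$. Put
\[
 \tmix(\eta)=\min\{t:\|P^t(x_0,\cdot)-\pi\|_{\rm TV}\le\eta\},
\]
and let $g_n$ be the largest distance from $x_0$ to a point of $\cX_n$. With natural logarithms, define
\[
 \kappa=\log\frac{24!}{4!^6}=35.716\ldots,\qquad t_*=\frac{\kappa n^2}{4\log n}.
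\]

\begin{theorem}\label{thm:main}
For every fixed $\eta\in(0,1)$, we have $\tmix(\eta)=(1+o(1))\,t_*$.
\end{theorem}

\begin{theorem}\label{thm:god}
God's number satisfies $g_n=(1+o(1))\,t_*$. The same holds if a half turn counts as two moves.
\end{theorem}

The \emph{level} of a slice is its distance from the center of the cube. The outer slices and, for odd $n$, the middle slices are the \emph{core} slices. We number the other levels $1,\dots,r$, where $r=\lfloor n/2\rfloor-1$, and call them \emph{indices}. An index has $18$ moves. The \emph{type} of such a move consists of its axis, its side and its angle.

Two slices cross the face of a facelet at that facelet. If their levels are distinct indices $i$ and $j$, the facelet belongs to the \emph{cluster} $\{i,j\}$. The remaining $O(n)$ facelets form the \emph{scaffold}. The coloring of a cluster ranges over a fixed set $\Omega$ with
\[
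 \omega:=\log|\Omega|=2\kappa .
\]
It is changed only by moves of its two indices and by outer moves; see Subsection~\ref{subsec:clusters}.

\begin{remark}[Scope]
Theorem~\ref{thm:main} concerns the chain started at the solved position, whose symmetry the proof uses. We obtain no rate for the terms $o(1)$ and no bound on the cutoff window beyond $o(t_*)$.
\end{remark}

\begin{remark}[The $\ell^2$ distance]
With probability $e^{-O(t/n)}$, none of the first $t$ moves is a core move or a move of index $1$. Each cluster $\{1,j\}$ then has at most $4^6$ possible colorings, so the position lies in a set of $\pi$-measure $e^{-cn}$. Hence the $\ell^2$ distance to $\pi$ stays large until $t$ is of order $n^2$. The usual upper bound by eigenvalues therefore misses the order of the mixing time.
\end{remark}

\subsection{Related work}

\paragraph{The cube.}
For $n=3$, God's number in the face-turn metric is $20$ \cite{rkdd}, and a lower bound on the mixing time is computed in \cite{qry}. For general $n$, Salkinder counts the positions and derives an explicit lower bound on God's number \cite{salkinder}. The upper bound of \cite{ddelw} treats many clusters in parallel and groups equal patterns, an idea that goes back to Lupanov \cite{lupanov}. We use that method for a small fraction of the clusters.

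\paragraph{The torus shuffle.}
Shang analyzes the shuffle that rotates rows and columns of a square board \cite{shang}. That paper turns a correlation inequality into an entropy inequality. It proves the correlation inequality by sorting components according to depth, with a dimension factor for each component. Lemma~\ref{lem:depth} is an elementary version of this argument for product spaces, and it drives Section~\ref{sec:production}. Two other devices used here have analogues in the same paper. One is the second moment count of common neighbors behind its fourth trace bound \cite[Lemma~3.3]{shang}. The other is the use of parallel three-cycles that share the rotation of one line \cite[Lemma~4.3]{shang}.

\paragraph{Cutoff and entropy.}
Cutoff at the time given by entropy is known for Ramanujan graphs \cite{lp}, for sparse random chains \cite{bcs} and for random Cayley graphs of abelian groups \cite{ho}. Those proofs use optimal spectral bounds or the randomness of the graph. Our integration in size and time is modeled on area theorems in coding theory \cite{mmu,kkmpsu} and on adaptive interpolation \cite{bm}. The embedding in a larger system resembles the use of longer Reed--Muller codes in \cite{rp}. The last stage of the mixing proof is a form of the leftover hash lemma \cite{ill}.

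\subsection{Outline of the proof}\label{subsec:outline}

We run every move at rate $1/18$ in continuous time. Each index then moves at rate one and the cube moves at rate $n/2$, so that $t_*$ corresponds to the time $T_*=\kappa n/(2\log n)$. We also add indices $r+1,\dots,n$, with their clusters and scaffold facelets. This gives a larger cube with the same core, and the original cube is a part of it. Permuting the indices preserves the law of the process.

Let $Z$ be the coloring of the whole scaffold. The \emph{star} $Y_k\in\Omega^{k-1}$ is the coloring of the clusters $\{i,k\}$ with $i<k$. Put $X^k=(Z,Y_2,\dots,Y_k)$. For a random element $Y$ of $\Omega^d$ and a $\sigma$-field $\cE$, write $\PP(Y\mid\cE)$ for the conditional probability of the value actually taken, and define
\[
 \iota(Y\mid\cE)=\log\bigl(|\Omega|^d\,\PP(Y\mid\cE)\bigr).
\]
Fix a small $\eps>0$, and set
\[
 \iota_k(T)=\iota\bigl(Y_k(T)\mid X^{k-1}(T)\bigr),\qquad
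 p_k(T)=\PP(\iota_k(T)\ge\eps n).
\]
Thus $p_k(T)$ is the probability that the last star is still far from uniform given the rest. The \emph{deficit} $D_k(T)$ is the logarithm of the number of possible values of $X^k$, minus the entropy $H(X^k(T))$. It is nonnegative and nonincreasing in $T$, and $D_k-D_{k-1}=\E\iota_k$.

Put
\[
 h(T)=(1-5\eps)T\log n,\quad \Delta=\lceil n^{1-\eps/2}\rceil,\quad T_0=\log^3n,\quad \tau=n^{-\eps}.
\]
The proof rests on two estimates:
\begin{align}
 D_k(T)-D_{k-1}(T)&\le p_k(T)\,(\omega k-h(T))_++3\eps n,\label{eq:size}\\
 D_k(T+T_0)-D_k(T+T_0+\tau)&\ge\tau k\log n\,\bigl((1-2\eps)p_{k-2\Delta}(T)-o(1)\bigr).\label{eq:time}
\end{align}
Both hold for $\eps n\le k\le n$. The first holds for $n/\log^2n\le T\le n$, and the second for all $T\ge0$.

\paragraph{Adding an index.}
The times of the moves of index $k$ contain about $T\log n$ units of entropy. A collision bound shows that this entropy passes into $Y_k$, up to its capacity $\omega k$. This gives \eqref{eq:size}. The collision bound alone would prove mixing only after $2t_*$ moves, because the last star has twice the average size.

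\paragraph{Entropy production.}
If a star is far from uniform, then the time of a move of its index can be read from the position after a short interval. Such a move adds about $\log n$ to the entropy. This gives \eqref{eq:time}.

\paragraph{Combining the estimates.}
We increase $k$ and $T$ together along the line $h(T)=\omega k/2$. The increase allowed by \eqref{eq:size} and the decrease forced by \eqref{eq:time} then cancel, whatever the values of $p_k$. The deficit stays small, and the line reaches $k=r$ at about the time $T_*$. A short final stage turns a small deficit into a small total variation distance.

\subsection{Organization and notation}

Section~\ref{sec:mixing} deduces Theorem~\ref{thm:main} from the two estimates and from the collision bound. Sections~\ref{sec:size} and~\ref{sec:production} prove these statements, and Section~\ref{sec:god} proves Theorem~\ref{thm:god}. Appendix~\ref{sec:scaffold} treats the scaffold.

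Products act from right to left. The constants $c,C>0$ are absolute. Asymptotic notation refers to $n\to\infty$ with $\eps$ fixed, uniformly in $k$ and $T$, and $n$ is always large in terms of $\eps$. Norms and inner products use counting measure. For a measure $\nu$, its total mass is $|\nu|$.

\subsection{Clusters and positions}\label{subsec:clusters}

A facelet of the cluster $\{i,j\}$ is described by a triple $(e_1,e_2,e_3)$ of mutually perpendicular signed coordinate vectors. It lies on the face $e_3$, in the slice of level $i$ on the side $e_1$, and in the slice of level $j$ on the side $e_2$. The $48$ triples form two \emph{halves} of size $24$, according to orientation. Each half has four facelets on each face. Let $\Omega$ be the set of colorings that use every color four times in each half.

A move of index $i$ on the side $e$ rotates about $e$ the triples with $e_1=e$. A move of index $j$ does the same for $e_2=e$, and an outer move for $e_3=e$. Call these three sets of permutations $\cA$, $\cB$ and $\cF$. They preserve the halves and generate a group $\Gamma$ that does not depend on $n,i,j$. Put $N=A_{24}\times A_{24}$. This group is normalized by $\Gamma$ and is transitive on $\Omega$. Let $\cC$ be the set of elements that are three-cycles on both halves. It is a single conjugacy class of $N$.

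\begin{lemma}\label{lem:group}
\begin{enumerate}
\item[(i)] If $a\in\cA$ and $b\in\cB$ have the same axis, they commute. Otherwise their commutator lies in $\cC$.
\item[(ii)] The normal closure in $\Gamma$ of these commutators is $N$.
\item[(iii)] Let $I,J$ be disjoint sets of indices and let $g\in N$. Some sequence of at most $C(|I|+|J|)$ moves acts as $g$ on every cluster $\{i,j\}$ with $i\in I$ and $j\in J$, and fixes all other facelets.
\end{enumerate}
\end{lemma}
\begin{proof}
For equal axes the supports of $a$ and $b$ are disjoint. For different axes they share exactly one facelet $x$ in each half. There $aba^{-1}b^{-1}$ is a three-cycle on $\{x,ax,bx\}$. This proves (i).

In each half these three-element sets cover the half, and any two are joined by a chain of intersecting ones. The three-cycles on such a family generate the alternating group \cite[Lemma~1.2]{shang}. Hence the normal closure is a subgroup of $N$ that projects onto both factors. Now take quarter turns $a,b$ on perpendicular sides $e,e'$, and a turn $f$ of the face $e\times e'$. The supports of $f$ and of $aba^{-1}b^{-1}$ share only the facelet $(e,e',e\times e')$. Their commutator is thus a three-cycle in one half and the identity in the other. Since $A_{24}$ is simple, (ii) follows.

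For (iii), write $g$ as a bounded product of conjugates of these commutators. Replace each letter from $\cA$ by the moves of that type for all $i\in I$, and each letter from $\cB$ by those for all $j\in J$. The result acts as $g$ on the required clusters. On any other cluster, and on each orbit of the scaffold, the moves of $I$ or those of $J$ act trivially, so every commutator does.
\end{proof}

\begin{proposition}\label{prop:positions}
Let $\cZ_n$ be the set of reachable colorings of the scaffold. Then $\cX_n=\cZ_n\times\Omega^{\binom r2}$, and $\log|\cX_n|=\kappa n^2/4+O(n)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:group}(iii), any one cluster can be given any coloring in $\Omega$ without changing anything else. Also $\log|\cZ_n|=O(n)$.
\end{proof}

\section{Entropy decay and cutoff}\label{sec:mixing}

We often use the following form of Markov's inequality. If $q$ is an $\cE$-measurable probability vector, then $q(Y)/\PP(Y\mid\cE)$ has mean at most one, so
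\begin{equation}\label{eq:lr}
 \PP\bigl(q(Y)\ge e^\lambda\,\PP(Y\mid\cE)\bigr)\le e^{-\lambda}.
\end{equation}
Suppose that $Y'$ consists of some of the coordinates of $Y$ and that $\cE'\subseteq\cE$. Take for $q$ the law of $Y'$ given $\cE'$, times the uniform law on the other coordinates. Then
\begin{equation}\label{eq:mono}
 \PP\bigl(\iota(Y'\mid\cE')\ge\iota(Y\mid\cE)+\lambda\bigr)\le e^{-\lambda}.
\end{equation}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}, upper bound]
\step{Step 1: The deficit along a line.}
Since $D_k$ is nonincreasing, integrating \eqref{eq:time} gives, for $T_0\le a\le b-\tau$,
\begin{equation}\label{eq:integrated}
 D_k(a)-D_k(b)\ge k\log n\int_a^{b-\tau}\bigl((1-2\eps)p_{k-2\Delta}(T-T_0)-o(1)\bigr)\,dT .
\end{equation}
Put $\sigma=\omega/(2(1-5\eps)\log n)$ and $\theta_k=k\sigma$, so that $h(\theta_k)=\omega k/2$. Put $S=\eps n/\log n$. Let $\bar D_k$ and $\bar p_k$ be the averages of $D_k$ and $p_k$ over $[\theta_k,\theta_k+S]$. The quantities $T_0$, $\tau$ and $\Delta\sigma$ are $o(S)$. Shifting the endpoints by such amounts changes an average of $p_k$ by $o(1)$.

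For $k-1\ge\eps n$, write $\bar D_k-\bar D_{k-1}$ as
\[
 \frac1S\int_0^S\bigl[D_k-D_{k-1}\bigr](\theta_k+s)\,ds
 -\frac1S\int_0^S\bigl[D_{k-1}(\theta_{k-1}+s)-D_{k-1}(\theta_k+s)\bigr]\,ds .
\]
By \eqref{eq:size}, the first term is at most $(\omega k/2)\bar p_k+3\eps n$. By monotonicity and \eqref{eq:integrated}, the term subtracted is at least
\[
 \frac\sigma S\bigl[D_{k-1}(\theta_k)-D_{k-1}(\theta_{k-1}+S)\bigr]
 \ge\frac{\omega k}{2}\,\bar p_{k-1-2\Delta}-o(n).
\]
Sum over $k_1<k\le k_2$, where $k_1=\lceil\eps n\rceil$ and $k_2=r+2\Delta$. Since $0\le\bar p_k\le1$, shifting the summation index gives
\[
 \sum_kk(\bar p_k-\bar p_{k-1-2\Delta})=O(\Delta n).
\]
Also $\bar D_{k_1}\le\omega k_1^2/2+O(n)$. Therefore
\[
 D_{k_2}(\theta_{k_2}+S)\le\bar D_{k_2}\le C\eps n^2 .
\]
Apply \eqref{eq:integrated} with $k=k_2$ to the next $\sqrt\eps\,n/\log n$ units of time. As $D_{k_2}\ge0$, we find a time $T_1$ with
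\begin{equation}\label{eq:T1}
 T_*\le T_1\le(1+C\sqrt\eps)T_*,\qquad p_r(T_1)\le C\sqrt\eps .
\end{equation}

\step{Step 2: Putting the bad indices first.}
We now consider only clusters with both indices in $[r]$, at time $T_1$. For $j\in[r]$, let $\iota^{(j)}$ be the value of $\iota$ for the clusters containing $j$, given $Z$ and all the other clusters. By symmetry it has the law of $\iota_r(T_1)$. Put $B=\{j:\iota^{(j)}\ge\eps n\}$ and $\alpha=\eps^{1/8}$. By \eqref{eq:T1} and Markov's inequality, $|B|\le\alpha^2n$ except with probability $C\alpha^2$.

Let $M_1$ be the number of moves of the original cube up to time $T_1$. For small $\eps$, at most $e^{\alpha n}$ values of $(B,M_1)$ satisfy $|B|\le\alpha^2n$ and $M_1\le n^2$. Outside an event of probability $C\alpha^2+o(1)$, the pair $(B,M_1)$ therefore takes such a value that has probability at least $e^{-2\alpha n}$. Fix one of these values, and let $\PP'$ be the conditional law.

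Order $[r]$ with $B$ first. Let $V_j$ be the coloring of the clusters joining $j$ to earlier indices. Let $\Xi_j$ consist of $Z$ and the clusters among the earlier indices. Write $\iota'$ for $\iota$ computed under $\PP'$. We claim that
\begin{equation}\label{eq:flat}
 \PP'\bigl(\iota'(V_j\mid\Xi_j)>7\alpha n\bigr)\le2e^{-\alpha n}\qquad(j\in[r]).
\end{equation}
For $j\in B$ we have $\iota'\le\omega\alpha^2n\le7\alpha n$. Let $j\notin B$. By \eqref{eq:mono} with $\lambda=3\alpha n$, we have $\iota(V_j\mid\Xi_j)\le\eps n+3\alpha n$ except with $\PP'$-probability $e^{-\alpha n}$. By \eqref{eq:lr} under $\PP'$, we have $\PP'(\Xi_j)\ge e^{-\alpha n}\PP(\Xi_j)$ with the same exception. Finally, $\PP'(V_j,\Xi_j)\le e^{2\alpha n}\PP(V_j,\Xi_j)$. Together these give \eqref{eq:flat}.

\step{Step 3: The final stage.}
Run the process for a further time $T_2$ with $h(T_2)=8\alpha n$. Theorem~\ref{thm:size} splits the new moves of each index $j$ into a skeleton $\cS_j$ and a vector of fine positions. Let $\cS$ consist of all the skeletons and the new core moves. Then $\cS$ and $Z(T_1)$ determine the final scaffold and the number of new moves.

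Fix $j$, and condition on $\Xi_j$, on $\cS$, and on the new moves of the earlier indices. This determines the final clusters among the earlier indices. Let $d$ be the number of earlier indices. Let $\nu$ be the conditional law of $V_j$ under $\PP'$, restricted to the values where $\iota'\le7\alpha n$. Then $\max\nu\le e^{7\alpha n}|\Omega|^{-d}$. With $U\nu$ as in Theorem~\ref{thm:size}, the Cauchy--Schwarz inequality gives
\[
 \bigl\|U\nu-|\nu|\,\mathrm{Unif}\bigr\|_1^2\le|\Omega|^d\|U\nu\|_2^2-|\nu|^2 .
\]
On the good event of that theorem, the right-hand side has mean at most $n^{-10}+e^{-\alpha n}$. By \eqref{eq:flat}, the conditional law of the final value of $V_j$ is thus at expected distance $O(n^{-5})$ from uniform. By convexity the same holds when we condition only on $\cS$, $Z(T_1)$ and the final clusters among the earlier indices.

Sum these distances over $j$. Under $\PP'$, the final clusters are uniform and independent of $(\cS,Z(T_1))$, up to an error $o(1)$ in total variation.

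\step{Step 4: Return to discrete time.}
Let $M$ be the number of moves of the original cube up to time $T_1+T_2$. Average Step~3 over the values of $(B,M_1)$. Up to an error $C\alpha^2+o(1)$, the final clusters are uniform and independent of the pair formed by $M$ and the final scaffold.

Given $M=t$, the cube has law $P^t(x_0,\cdot)$. With probability $1-o(1)$ we have $t_*/2\le M\le(1+C\alpha)t_*$. For some $t$ in this range, $P^t(x_0,\cdot)$ is therefore within $C\alpha^2+o(1)$ of the product of its scaffold marginal and the uniform law on the clusters. By Lemma~\ref{lem:scaffold} and Proposition~\ref{prop:positions}, this product is within $o(1)$ of $\pi$. Since $\eps$ can be arbitrarily small, $\tmix(\eta)\le(1+o(1))t_*$.
\end{proof}

\subsection{The matching bounds}

At most $(9n+1)^t$ positions lie within $t$ moves of $x_0$. For $t\le(1-\eps)t_*$ this is $o(|\cX_n|)$, by Proposition~\ref{prop:positions}. This proves the lower bounds in Theorems~\ref{thm:main} and~\ref{thm:god}.

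\section{Adding an index}\label{sec:size}

\subsection{Setting and statement}

Fix an index $k$ and a set $I$ of other indices. On the cluster $\{i,k\}$, the moves of $i\in I$ act through $\cA$ and those of $k$ through $\cB$. The moves of the indices in $I$ form the \emph{environment}.

\begin{theorem}\label{thm:size}
Let $n/\log^2n\le T\le n$. Given the core moves, the moves of index $k$ in $[0,T]$ can be encoded as a skeleton $\cS_k$ and a vector of fine positions, with the following properties.
\begin{enumerate}
\item[(i)] The core moves and $\cS_k$ determine the ordered sequence of the core moves and the moves of index $k$.
\item[(ii)] For a measure $\nu$ on $\Omega^I$ with $|\nu|\le1$, let $U\nu$ be its image under all the moves in $[0,T]$, averaged over the fine positions of index $k$ only. On an event of probability at least $1-n^{-10}$, determined by the core moves and $\cS_k$, the mean over the environment satisfies
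\[
 \E\|U\nu\|_2^2\le(1+n^{-10})|\nu|^2|\Omega|^{-|I|}+e^{-h(T)}\max\nu .
\]
\end{enumerate}
Moreover, \eqref{eq:size} holds.
\end{theorem}

\subsection{A mixing pattern}

For each $f\in\langle\cB,\cF\rangle$ choose a nonempty word $w_f$ in $\cB\cup\cF$ that represents $f$. List the words ``$w_f$, then its formal inverse'' for all $f$, and repeat the list $|\Gamma|$ times. Call the resulting fixed word $u_1,\dots,u_\ell$ the \emph{pattern}. It acts trivially on the whole cube, and so does its subword of outer moves.

We say that the pattern \emph{occurs} on $[s,s+2\ell+1]$ if the core moves and the moves of index $k$ in this interval are exactly $u_1,\dots,u_\ell$, with $u_a$ at a time in $(s+2a-1,s+2a)$. This event has a fixed positive probability.

\begin{lemma}\label{lem:pattern}
Fix an occurrence of the pattern, and let the moves of index $i$ be random. The element of $\Gamma$ applied to the cluster $\{i,k\}$ during the occurrence has a law that dominates $c$ times the uniform law on $N$.
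\end{lemma}
\begin{proof}
Inserting $a\in\cA$ just after $w_f$ contributes $f^{-1}af$. These conjugates generate the normal closure of $\cA$ in $\Gamma$, which contains $N$ by Lemma~\ref{lem:group}. Each element of $N$ is thus a product of at most $|\Gamma|$ of them, and each repetition of the list can supply one. Consecutive letters of the pattern are at least one unit of time apart. Hence any such choice of insertions, with no other move of index $i$, has probability at least $c$.
\end{proof}

\subsection{Counting collisions}

A \emph{schedule} prescribes the core moves and the moves of index $k$, with their times, except that $m$ \emph{mobile} moves of index $k$ have $R$ possible times each. It is \emph{admissible} if time is divided into blocks so that the following hold.
\begin{enumerate}
\item[(a)] Each block has an initial part that contains an occurrence of the pattern and no mobile move.
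\item[(b)] The possible times of each mobile move lie in a \emph{slot}, an interval in the remaining part of a block that contains no other move of the schedule. The slots are disjoint, and those in one block have total length at most one.
\item[(c)] The possible times of a mobile move are at least $\delta$ apart, where $m\delta\ge n^\eps$.
\end{enumerate}
A vector $\mathbf p\in[R]^m$ selects the times. Together with the environment it gives a bijection $U_{\mathbf p}$ of $\Omega^I$. Let $U\nu$ be the average of the images $U_{\mathbf p}\nu$.

\begin{lemma}\label{lem:collision}
For an admissible schedule, $|I|\le n$ and $|\nu|\le1$,
\[
 \E\|U\nu\|_2^2\le(1+n^{-10})|\nu|^2|\Omega|^{-|I|}+2^mR^{-(1-\eps)m}\max\nu .
\]
\end{lemma}
\begin{proof}
\step{Step 1: Two copies.}
For independent uniform $\mathbf p$ and $\mathbf p'$, the left-hand side equals
\[
 \sum_{x,x'}\nu(x)\nu(x')\,\PP(U_{\mathbf p}x=U_{\mathbf p'}x').
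\]
The two vectors differ in fewer than $\eps m$ places with probability at most $2^mR^{-(1-\eps)m}$. Since $U_{\mathbf p'}$ is a bijection, such pairs contribute at most the second term of the bound.

Now fix vectors that differ in at least $\eps m$ places, and fix $i\in I$. Let $g,g'\in\Gamma$ be the two products applied to the cluster $\{i,k\}$. They contain the same letters, so $g^{-1}g'\in N$. We prove that
\begin{equation}\label{eq:equi}
 \bigl|\PP(g^{-1}g'=z)-|N|^{-1}\bigr|\le e^{-c\eps n^\eps}\qquad(z\in N).
\end{equation}
This suffices, because $N$ is transitive on $\Omega$ and the moves of different $i\in I$ are independent.

\step{Step 2: The operator of a block.}
The two products over one block have the form $vy$ and $v'y$. Here $y$ comes from the initial part and is independent of $(v,v')$. Reading the blocks from last to first builds $g^{-1}g'$ by independent steps $z\mapsto y^{-1}v^{-1}zv'y$. The Markov operator of such a step is $Q_1Q_2$, where
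\[
 Q_1\psi(z)=\E\psi(v^{-1}zv'),\qquad Q_2\psi(z)=\E\psi(y^{-1}zy).
\]
Both operators are doubly stochastic on $N$.

Let $J$ be the union of the intervals between the two times of the mobile moves in this block, and let $\lambda\le1$ be its length. We claim that $Q_1Q_2$ has norm at most $1-c\lambda$ on functions of mean zero. The lengths $\lambda$ add up to at least $\eps m\delta\ge\eps n^\eps$, so the claim gives \eqref{eq:equi}.

\step{Step 3: Contraction.}
By Lemma~\ref{lem:pattern}, a fixed positive fraction of the law of $y$ is a mixture of uniform laws on cosets of $N$. The corresponding part of $Q_2$ takes its values in the class functions on $N$. It therefore suffices to show that $\|Q_1\psi\|_2\le(1-c\lambda)\|\psi\|_2$ for class functions $\psi$ of mean zero.

Condition on the moves of index $i$ outside $J$. With probability $e^{-\lambda}\ge\lambda/5$ there is none in $J$, and then $v=v'=v_0$, say. With probability $\frac23\lambda e^{-\lambda}\ge\lambda/5$ there is exactly one, and its axis differs from that of the mobile move in its slot. Then $z_0=v'v^{-1}$ lies in $\cC$. These two outcomes contribute the functions $\psi_0(z)$ and $\psi_1(zz_0)$, where
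\[
 \psi_0(z)=\psi(v_0^{-1}zv_0),\qquad\psi_1(z)=\psi(v^{-1}zv).
\]
Both contributions have the norm of $\psi$.

Suppose that they are equal. Since $\psi_0$ and $\psi_1$ are class functions, $\psi_1(zz_1)=\psi_0(z)$ then holds for every $z_1\in\cC$. So $\psi_1$ is invariant under right multiplication by $\cC^{-1}\cC$, which generates $N$. Hence $\psi=0$. There are finitely many choices of $v_0,v,z_0$. By compactness, the sum of the two contributions has norm at most $(2-c)\|\psi\|_2$ in every case. Pairing mass $\lambda/5$ of the first outcome with mass $\lambda/5$ of the second proves the claim.
\end{proof}

\subsection{Proof of the first estimate}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
\step{Step 1: The skeleton.}
Divide $[0,T]$ into blocks of length $\lceil\log^3n\rceil$, adding the remainder to the last block. Reserve the first $\lceil\log^2n\rceil$ units of each block. Cut the rest into intervals of length $1/\lceil n^\eps\rceil$, discarding a last incomplete one. Such an interval is a slot if it contains exactly one move of index $k$ and no core move.

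Cut each slot into $R=\lceil n^{1-3\eps}\rceil$ equal parts. The fine position of its move is the number of the part that contains it. The skeleton records everything else about the moves of index $k$, including their offsets within the parts. Given the core moves and the skeleton, the fine positions are independent and uniform. Property (i) is immediate.

Each reserved part contains the pattern except with probability $e^{-c\log^2n}$. Chernoff bounds show that, except with probability smaller than any power of $n$, each block has at most $n^\eps$ slots and there are $m\ge(1-\eps)T$ slots in all. The spacing $\delta$ is of order $n^{-1+2\eps}$, so $m\delta\ge n^\eps$. The schedule is then admissible, and
\[
 2^mR^{-(1-\eps)m}\le n^{-(1-4\eps)m}\le e^{-h(T)}.
\]
Lemma~\ref{lem:collision} gives (ii).

\step{Step 2: The last star.}
Let $\cE$ contain all the moves, except for the fine positions of index $k$. By (i), it determines $X^{k-1}(T)$. Apply (ii) with $I=[k-1]$ and with $\nu$ the point mass at the solved star. Markov's inequality gives, with probability $1-o(1)$,
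\[
 \PP(Y_k(T)\mid\cE)\le e^{\eps n/3}\bigl(2|\Omega|^{-(k-1)}+e^{-h(T)}\bigr).
\]
By \eqref{eq:mono}, we have $\iota_k(T)\le(\omega k-h(T))_++\eps n$ with probability $1-o(1)$. Always $\iota_k(T)\le\omega n$, and $\iota_k(T)<\eps n$ outside an event of probability $p_k(T)$. Taking expectations proves \eqref{eq:size}.
\end{proof}

\section{Entropy production}\label{sec:production}

\begin{theorem}\label{thm:time}
The estimate \eqref{eq:time} holds for $\eps n\le k\le n$ and $T\ge0$.
\end{theorem}

Without outer moves, the commutators generate only a proper subgroup of $N$, and a short time interval rarely contains an outer move. A star could thus be far from uniform and yet be invariant under the available three-cycles. Lemma~\ref{lem:orbit} excludes this possibility. Both that lemma and the theorem use the following correlation bound.

\subsection{Components of small and large depth}

\begin{lemma}\label{lem:depth}
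For each $a>0$ there is $\beta>0$ such that the following holds for large $n$. Let $\Xi$ be a product of at most $n$ sets, each of size at most $|\Omega|$. Let $Q$ be a tensor product of doubly stochastic operators on these sets, each of norm at most $1-\rho$ on functions of mean zero. If $F$ is supported on at most $e^{-an}|\Xi|$ points, then
\[
 \|QF\|_2\le\bigl(e^{-an/4}+e^{-\beta\rho n}\bigr)\|F\|_2 .
\]
\end{lemma}
\begin{proof}
For a set $A$ of coordinates, consider the functions that have mean zero in each coordinate of $A$ and do not depend on the others. Call $|A|$ the depth of this component. The components form an orthogonal decomposition. The operator $Q$ preserves each of them, with norm at most $(1-\rho)^{|A|}$.

Let $E$ be the projection onto the components of depth at most $\beta n$. Its rank is at most $\sum_{d\le\beta n}\binom nd|\Omega|^d$, which is at most $e^{an/2}$ for small $\beta$. Its diagonal entries are all equal. Its restriction to functions on the support of $F$ therefore has squared Hilbert--Schmidt norm at most $e^{-an}e^{an/2}$. Thus $\|EF\|_2\le e^{-an/4}\|F\|_2$. On the other components $Q$ has norm at most $e^{-\beta\rho n}$.
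\end{proof}

\subsection{Concentration on orbits of three-cycles}

Put $T'=T+T_0$. Given $l$, choose $b\in\cB$ and $a_1,\dots,a_{l-1}\in\cA$ uniformly, independently of each other and of the process. Put $c_i=(ba_i)^{-1}a_ib$. Each $c_i$ is the identity or lies in $\cC$. Let $K$ denote the average over the group $\prod_i\langle c_i\rangle$, acting on functions on $\Omega^{l-1}$. Let $\varphi$ be the conditional law of $Y=Y_l(T')$ given $X^{l-1}(T')$.

\begin{lemma}\label{lem:orbit}
There is $\gamma>0$, depending only on $\eps$, with the following property. For some $l\in[k-2\Delta,k-\Delta]$, the random set $A=\{y:\varphi(y)\ge e^{\gamma n}K\varphi(y)\}$ satisfies
\[
 \PP(Y\in A)\ge p_{k-2\Delta}(T)-o(1).
\]
\end{lemma}
\begin{proof}
\step{Step 1: Revealing the recent moves.}
Let $W$ be the sequence of moves made in $(T,T']$. Its entropy is $O(n\log^4n)$. By the chain rule, the mutual informations $I(W;Y_l(T')\mid X^{l-1}(T'))$ add up over $l$ to at most $H(W)$. Choose $l$ in the stated range for which this information is at most $H(W)/\Delta=o(n)$.

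Let $\varphi^W$ be the conditional law of $Y$ given $X^{l-1}(T')$ and $W$. For every fixed $\gamma>0$, with probability $1-o(1)$,
\begin{equation}\label{eq:reveal}
 \varphi(Y)\ge e^{-\gamma n}\varphi^W(Y),\qquad K\varphi(Y)\le e^{\gamma n}K\varphi^W(Y).
\end{equation}
For the first inequality, $\log(\varphi^W(Y)/\varphi(Y))$ has mean $o(n)$, and its negative part has mean at most one by \eqref{eq:lr}. The second is \eqref{eq:lr} applied to the orbit of $Y$ under $\prod_i\langle c_i\rangle$.

\step{Step 2: Going back to time $T$.}
Let $\psi$ be the conditional law of $Y^0=Y_l(T)$ given $X^{l-1}(T)$. Let $g_i\in\Gamma$ be the action of $W$ on the cluster $\{i,l\}$. Then
\[
 \varphi^W(Y)=\psi(Y^0),\qquad K\varphi^W(Y)=K'\psi(Y^0),
\]
where $K'$ averages over $\prod_i\langle g_i^{-1}c_ig_i\rangle$.

With probability $1-o(1)$, the core moves and the moves of index $l$ contain $\log^2n$ disjoint occurrences of the pattern in $(T,T']$. Given these moves, the $g_i$ are independent. By Lemma~\ref{lem:pattern}, each has a law within $e^{-c\log^2n}$ of a mixture of uniform laws on cosets of $N$. At a cost $o(1)$ in total variation, we may therefore take the elements $g_i^{-1}c_ig_i$ to be independent of each other and of the position at time $T$. Each is the identity with probability $1/3$ and is otherwise uniform on $\cC$.

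Then $\E K'=Q_0^{\otimes(l-1)}$ for a fixed average $Q_0$ of orthogonal projections on $\mathbb R^\Omega$. As $\cC$ generates the transitive group $N$, the operator $Q_0$ has norm less than one on functions of mean zero.

\step{Step 3: The correlation bound.}
Put $G=\{y:\psi(y)\ge e^{\eps n/2}|\Omega|^{-(l-1)}\}$. By \eqref{eq:mono} and the symmetry of the indices,
\[
 \PP(Y^0\in G)\ge p_{k-2\Delta}(T)-o(1).
\]
The set $G$ has density at most $e^{-\eps n/2}$. Put $F=\one_G\sqrt\psi$. Lemma~\ref{lem:depth} gives $\langle F,(\E K')F\rangle\le2e^{-4\gamma n}$ for some $\gamma=\gamma(\eps)>0$.

Call $y\in G$ bad if $\psi(y)<e^{3\gamma n}K'\psi(y)$. For an orbit $O$ of the group behind $K'$, let $b_O$ be the $\psi$-mass of its bad points. On $O$ we have $K'\psi=\psi(O)/|O|$. Hence, if $\psi(O)>0$,
\[
 \sum_{y\in O}F(y)\ge b_O\Bigl(\frac{|O|}{e^{3\gamma n}\psi(O)}\Bigr)^{1/2}.
\]
By the Cauchy--Schwarz inequality,
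\[
 \langle F,K'F\rangle=\sum_O\frac1{|O|}\Bigl(\sum_{y\in O}F(y)\Bigr)^2
 \ge e^{-3\gamma n}\sum_O\frac{b_O^2}{\psi(O)}
 \ge e^{-3\gamma n}\Bigl(\sum_Ob_O\Bigr)^2 .
\]
So $Y^0$ is bad with probability $o(1)$. If $Y^0$ lies in $G$ and is not bad, and \eqref{eq:reveal} holds, then $Y\in A$.
\end{proof}

\subsection{Reading the time of a move}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
Take $l$ and $\gamma$ from Lemma~\ref{lem:orbit}, and consider the window $(T',T'+\tau]$.

\step{Step 1: One move at a time.}
Call an index $i\le k$ \emph{single} if it moves exactly once in the window. Let $s_i$ be the time of that move and $a_i$ its type. Give the other indices independent uniform types $a_i$, and give every index an independent uniform mark in $[0,1]$. Let $\cD$ record these types and marks and all information about the window, except for the times $s_i$ of the single indices.

Given all the moves in the window, $X^k(T'+\tau)$ is a bijective image of $X^k(T')$, which is independent of these moves. Hence
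\[
 H(X^k(T'+\tau))-H(X^k(T'))\ge I\bigl((s_i);X^k(T'+\tau)\mid\cD\bigr).
\]
Expand the right-hand side by the chain rule, in increasing order of the marks. There is a nonnegative term for each single index $j$, conditioned on the times of the single indices with smaller marks. Each $j\le k$ is single with probability $\tau e^{-\tau}$. It suffices to prove that, given that $j$ is single, its term has mean at least
\begin{equation}\label{eq:term}
 \bigl((1-2\eps)\PP(Y\in A)-o(1)\bigr)\log n .
\end{equation}

\step{Step 2: Erasing indices.}
Let $u$ be the mark of $j$. Erase every other index in $[k]$ that moves at least twice, or that is single with a mark above $u$. With probability $1-o(1)$ there is no core move in the window, $u\ge1/\log n$, and at most $\Delta$ indices are erased. Condition on such a value of $u$, on such an erased set, and on the absence of core moves.

Keep $j$ and the first $l-1$ other indices that were not erased. We observe only the scaffold and the clusters among the kept indices, which can only decrease the information. Relabel so that $j=l$ and the other kept indices form $[l-1]$, and put $b=a_j$. The relabeling is independent of the past, so it preserves the law at time $T'$. The kept indices $i<l$ are independent. Each has no move, or has one move at a time that has already been revealed. It moves in a given subinterval of length $s$ with probability $us/(1+u\tau)$.

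As there is no core move, $\cD$ determines the action of the window on the scaffold. We can therefore recover $X^{l-1}(T')$ from the observation. On the cluster $\{i,l\}$ the window acts as $b$, as $ba_i$, or as $a_ib$, according to whether $i$ has no move, $s_i<s_j$, or $s_i>s_j$. Undo $b$ in the first case and $ba_i$ in the other two. The observed star becomes $C_{s_j}Y$, where $C_s$ applies $c_i$ in each coordinate with $s_i>s$.

\step{Step 3: Comparing two times.}
Cut the window into $R=\lceil n^{1-2\eps}\rceil$ equal parts, and reveal the offset of $s_j$ within its part. By the chain rule, it is enough to bound from below the information about the part. There remain $R$ equally likely times. If $s$ is the true time, the reciprocal of its posterior probability is
\[
 \Sigma=\sum_{s'}\frac{\varphi(C_{s'}^{-1}C_sY)}{\varphi(Y)},
\]
and the information about the part is $\log R-\E\log\Sigma$.

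Fix $s'\ne s$, and condition on $X^{l-1}(T')$ and on the types. This fixes $\varphi$ and $A$. The map $C_{s'}^{-1}C_s$ applies $c_i^{\pm1}$ in each coordinate independently, with a common sign and with a probability $\rho$ satisfying
\[
 \frac{n^{-1+\eps}}{4\log n}\le\rho\le\frac12 .
\]
Let $Q$ be its Markov operator and put $F=\one_A\sqrt\varphi$. Then
\[
 \E\Bigl[\one_{\{Y\in A\}}\Bigl(\frac{\varphi(C_{s'}^{-1}C_sY)}{\varphi(Y)}\Bigr)^{1/2}\Bigr]
 =\langle F,Q\sqrt\varphi\rangle\le\|Q^*F\|_2 .
\]
Each orbit of $\prod_i\langle c_i\rangle$ is a product of sets of size one or three, and it is preserved by $Q$. On a factor of size three, the norm of $Q^*$ on functions of mean zero is $(1-3\rho(1-\rho))^{1/2}\le1-\rho$. By the definition of $A$, the support of $F$ has density at most $e^{-\gamma n}$ in each orbit. Lemma~\ref{lem:depth}, applied on each orbit, gives $\|Q^*F\|_2\le n^{-2}$.

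\step{Step 4: Conclusion.}
For nonnegative numbers $x_i$ we have $\log(1+\sum x_i)\le2\sum\sqrt{x_i}$. Step~3 therefore gives
\[
 \E[\one_{\{Y\in A\}}\log\Sigma]\le2Rn^{-2}.
\]
Since $\E\Sigma\le R$, Jensen's inequality gives
\[
 \E[\one_{\{Y\notin A\}}\log\Sigma]\le\PP(Y\notin A)\log R+1 .
\]
The information is thus at least $\PP(Y\in A)\log R-2$. This proves \eqref{eq:term}, and Lemma~\ref{lem:orbit} completes the proof.
\end{proof}

\section{God's number}\label{sec:god}

When we choose the moves ourselves, each index can be given just as many moves as its star requires. The collision bound then loses no factor of two.

\begin{proof}[Proof of Theorem~\ref{thm:god}, upper bound]
We reach a given target from $x_0$. By Lemma~\ref{lem:scaffold}, $O(n)$ moves give the scaffold its target coloring. All later sequences will fix the scaffold. Divide $[r]$ into consecutive batches of size $\lceil\eps n\rceil$, the last one possibly smaller.

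\step{Step 1: A batch and the earlier indices.}
Let $J$ be a batch other than the first, and let $I$ be the set of earlier indices. We construct a schedule with $L=\lceil n^{1-\eps}\rceil$ blocks. Let $m$ be the least multiple of $4L$ with
\[
 m\ge\frac{\omega|I|}{(1-4\eps)\log n}.
\]
Each block is an occurrence of the pattern, followed by a unit interval cut into $m/L$ equal slots. Every slot holds the same quarter turn $b\in\cB$, with $R=\lfloor n^{1-2\eps}\rfloor$ equally spaced possible times. The spacing is $\delta=L/(mR)$, so the schedule is admissible. Moreover,
\[
 2^mR^{-(1-\eps)m}\le n^{-(1-3\eps)m}\le n^{-10}|\Omega|^{-|I|}.
\]

Let all $j\in J$ follow this schedule, each with its own vector $\mathbf p_j$. The outer moves are made once for the whole batch, and ties are ordered arbitrarily. Let the indices in $I$ move as a random environment. Call the resulting sequence $w$, and let $w_0$ be $w$ with the moves of $J$ deleted.

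The sequence $w_0^{-1}w$ acts trivially on facelets that involve no index of $J$. The schedule and its subword of outer moves are both trivial, so it also acts trivially on facelets that involve one index of $J$ and no other index of $I\cup J$. It therefore changes only clusters in $I\times J$ and clusters inside $J$. Its action on the clusters $I\times\{j\}$ depends on $\mathbf p_j$ and on no other position vector.

\step{Step 2: Reaching the target.}
Apply Lemma~\ref{lem:collision} to the point mass at the current coloring of $I\times\{j\}$. The fraction of $\Omega^I$ that no $\mathbf p_j$ produces is at most $|\Omega|^{|I|}\|U\nu\|_2^2-1$, whose mean is at most $2n^{-10}$. The bijection $w_0^{-1}$ does not change this fraction.

Choose $\xi=(\xi_i)_{i\in I}$ uniformly in $N^I$. If $y_j$ is the target on $I\times\{j\}$, then $\xi^{-1}y_j$ is uniform on $\Omega^I$. With probability $1-o(1)$, therefore, every $j\in J$ has a vector $\mathbf p_j$ that produces $\xi^{-1}y_j$, and the environment has $O(Ln)$ moves. Fix such an outcome. For each $g\in N$, apply Lemma~\ref{lem:group}(iii) to $\{i:\xi_i=g\}$ and $J$. These $O(n)$ further moves bring all of $I\times J$ to the target.

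The cost of the batch is $|J|m+O(n^{2-\eps})$, and all but $O(n^{2-\eps})$ of its moves are quarter turns. The sum of $|I||J|$ over the batches is at most $r^2/2$. The total cost so far is thus at most $(1+o(1))t_*/(1-4\eps)$.

\step{Step 3: Inside the batches.}
Here we use the grouping method of \cite{lupanov,ddelw}. Cut a batch $J$ into groups of size at most $d=\lfloor\log n/(2\log|N|)\rfloor$, with at most one smaller group. Fix a group. Each earlier index of the batch needs one element of $N$ for each index of the group. Sort these earlier indices into at most $|N|^d\le\sqrt n$ classes according to the elements they need.

For each class and each $g\in N$, one application of Lemma~\ref{lem:group}(iii) performs all the corrections equal to $g$. This costs $O(|J|+d\sqrt n)$ moves per group. The clusters inside the groups are corrected one at a time, with $O(nd)$ moves in all. Summed over the batches, the cost is at most $C\eps n^2/\log n+o(t_*)$. Since $\eps$ is arbitrary, the theorem follows for both ways of counting half turns.
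\end{proof}

\appendix
\section{The scaffold}\label{sec:scaffold}

\begin{lemma}\label{lem:scaffold}
Every coloring in $\cZ_n$ can be reached in $O(n)$ moves. For $t\ge n\log^3n$, the coloring of the scaffold after $t$ random moves is within $o(1)$ of uniform on $\cZ_n$ in total variation.
\end{lemma}
\begin{proof}
\step{Step 1: The group.}
Consider the scaffold facelets that involve no index other than $j$. The core moves and the moves of index $j$ generate a permutation group $\Lambda$ on them. This group depends only on the parity of $n$. Let $\Lambda_0$ be the subgroup generated by the core moves. Let $\Lambda_1$ be the normal closure of the moves of index $j$. It is generated by the conjugates $f^{-1}bf$, with $f\in\Lambda_0$ and $b$ a move of index $j$.

A sequence of moves acts on the scaffold through a tuple $(\lambda_1,\dots,\lambda_r)\in\Lambda^r$ whose entries agree modulo $\Lambda_1$. Conversely, every such tuple is obtained in $O(n)$ moves. A bounded sequence of core moves gives the common coset. A bounded product of conjugates $f^{-1}bf$ then adjusts $\lambda_j$ without changing the other entries. This proves the first assertion.

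\step{Step 2: Mixing.}
Condition on the core moves, on their places in the sequence, and on the index of every other move. The remaining types are independent, so the $\lambda_j$ are independent. Form a fixed template by listing, for each $f\in\Lambda_0$, a word for $f$, two unspecified moves of index $j$, and the inverse word. Repeat the list $|\Lambda|$ times. The identity and each move of index $j$ are products of two moves of that index. Filling the template with uniform types therefore gives every element of $\Lambda_1$ with positive probability.

With probability $1-o(1)$, for every $j$, the subsequence of core moves and moves of index $j$ contains $\log^2n$ disjoint copies of the template. Each $\lambda_j$ is then within $e^{-c\log^2n}$ of uniform on its coset of $\Lambda_1$.

The common coset performs a random walk on $\Lambda/\Lambda_1$ with one step for each core move, and the number of steps tends to infinity in probability. This walk is irreducible. It is aperiodic because the identity is a product of two core moves and also of three. Hence $(\lambda_1,\dots,\lambda_r)$ is within $o(1)$ of uniform on the group of Step~1. The image of this uniform law is the uniform law on the orbit $\cZ_n$.
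\end{proof}

\end{document}
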